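\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\bF}{\breve F}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\BB}{\mathbb B}
\newcommand{\bn}{\mathbf n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\tw}{\mathbin{\widetilde\times}}

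\begin{document}
\title[Witt Vector Schubert Varieties]{The $\varphi$-Rationality of Witt Vector Schubert Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14M15, 14G45, 13A35, 20G25}
\keywords{Witt vectors, lattice varieties, Schubert varieties, perverse sheaves}

\begin{abstract}
Cass and Louren\c co have conjectured that all Schubert varieties in Witt vector affine flag varieties are $\varphi$-rational. We first show that a counterexample of least codimension can be moved into the affine Grassmannian and arbitrarily far into the dominant chamber. We then study zastava spaces over a disc of mixed characteristic and prove a vanishing theorem for their compactly supported cohomology modulo $p$. From this we deduce the conjecture for every unramified group over $\mathbb Q_p$ when $p$ is at least the Coxeter number, and a similar result over finite extensions of $\mathbb Q_p$. In this range the mod $p$ intersection complexes are constant, and convolution preserves spherical perverse $\Fp$-sheaves.
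\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ with uniformizer $\pi$. Let $\bF$ be the completion of its maximal unramified extension and let $k$ be the residue field of $\bF$. For a perfect $k$-algebra $R$ write $W(R)$ for the ramified Witt vectors, whose elements are the sums $\sum_{i\ge0}[a_i]\pi^i$. Haboush \cite{Hab} set out to make the lattices in $\bF^n$ into the points of projective varieties. Haboush and Sano \cite{HS} took up the singularities of these varieties and asked how closely they resemble the Schubert varieties attached to $k((t))$. The choice of a scheme structure of finite type turned out to be delicate \cite{Kr}, and we use no result of \cite{HS}. The perfections are canonical. They were constructed by Zhu \cite{Zhu} and shown to be projective by Bhatt and Scholze \cite{BS}.

Over $k((t))$ the answer is known. Schubert varieties for simply connected split groups are normal, Cohen--Macaulay and $F$-rational \cite{Fa,Ca}, and this is the basis of Cass's mod $p$ Satake equivalence. The proofs rest on a Frobenius splitting of the Demazure resolution, which is not available for Witt vectors. Zhu conjectured that certain models of finite type are Cohen--Macaulay \cite[Appendix B]{Zhu}. Cass and Louren\c co proposed a statement that needs no model: every Witt vector Schubert variety $X$ is \emph{$\varphi$-rational} \cite[Conjecture 1.3]{CL}. This means that at each point the local cohomology of $\cO_X$ vanishes below the top degree and is simple in the top degree as a module with Frobenius. Equivalently, $\Fp[\dim X]$ is a simple perverse sheaf. They proved this for small Schubert varieties, those on which the parahoric group acts through its reduction modulo $\pi$.

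This paper proves the conjecture for Schubert varieties of every size, under a condition on $p$. Let $G$ be a reductive group that splits over $\bF$. Let $h$ be the largest Coxeter number of its simple factors, and put
\[
d=[\bF(\mu_p):\bF].
\]
The Main Theorem, Theorem~\ref{main}, says that \emph{if $d\ge h-1$ then all Schubert varieties for $G$, at every parahoric level, are $\varphi$-rational}. When $F$ is unramified over $\mathbb Q_p$ the condition reads $p\ge h$. For lattices of rank $n$ over $\mathbb Q_p$ it reads $p\ge n$. With no condition on $p$ we obtain $\varphi$-rationality in codimension at most $2d+1$. We do not settle the conjecture for smaller $d$, or for groups that remain nonsplit over $\bF$.

The proof uses no Frobenius splitting. Section~\ref{S:sch} reviews Schubert varieties and their mod $p$ intersection complexes. In Section~\ref{S:least} we show that a failure of least codimension gives a cohomology class that survives convolution on both sides. Over $k((t))$ one could now restrict the class to a transversal slice contracted by loop rotation. Neither the slice nor the rotation exists for Witt vectors. In Section~\ref{S:zas} we construct a substitute for the slice. It is a diamond, whose points have poles that move in a disc of mixed characteristic. In Section~\ref{S:van} we show that it has no compactly supported cohomology up to the middle degree. Tate twists appear here, and they are the source of the condition on $d$. In Section~\ref{S:main} convolution takes the place of loop rotation, and the Main Theorem follows. Section~\ref{S:comp} draws the consequences. An appendix collects what we use about diamonds.

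Several ideas are borrowed. Zastava spaces are due to Finkelberg and Mirkovi\'c \cite{FM}, and Hamann \cite{Ham} used them on the Fargues--Fontaine curve. Our slices imitate those of Braverman, Finkelberg and Nakajima \cite{BFN}. The strata of Section~\ref{S:zas} are a relative form of those of Kamnitzer \cite{Kam} and McNamara \cite{McN}. The computation in Section~\ref{S:van} is modelled on the geometric Gindikin--Karpelevich formula \cite{BFK}.

\section{Schubert Varieties}\label{S:sch}

All varieties are perfect. Cohomology is \'etale with coefficients in $\Fp$ unless other coefficients are shown. The components of an affine flag variety depend only on the simply connected cover of the derived group over $\bF$; see \cite{Zhu,AGLR}. An unramified extension of $F$ does not change $d$. So until Section~\ref{S:comp} we take $G$ to be split, semisimple and simply connected over $\cO_F$.

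Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$. Write $\alpha_i$ for the simple roots, $\omega_i$ for the fundamental weights and $w_0$ for the longest element of the finite Weyl group. Every coroot has height at most $h-1$.

Let $I\subset L^+G$ be the Iwahori subgroup attached to $B$. Put $\Fl=LG/I$ and $\Gr=LG/L^+G$, and let $e$ be the base point of $\Gr$. The Schubert cells $X_w^\circ\subset\Fl$ have closures $X_w$. The $L^+G$-orbits $\Gr_\mu$, for $\mu$ dominant, have closures $\Gr_{\le\mu}$. A pair $(x,y)$ of points of $\Gr$ has \emph{relative position} $\mu$ if $x^{-1}y\in\Gr_\mu$.

Let $S_\nu$ and $S^-_\nu$ be the orbits of $\pi^\nu e$ under $LU$ and $LU^-$. We use the following standard facts \cite{Zhu}. If $\Gr_{\le\mu}$ meets $S^-_\nu$ then $\nu\le\mu$. If $S_0$ meets $S^-_\nu$ then $\nu\le0$, and $S_0\cap S_0^-=\{e\}$. The orbits $S^-_\mu$ and $S_{w_0\mu}$ each meet $\Gr_{\le\mu}$ in one point, while $S_\mu$ and $S^-_{w_0\mu}$ meet it in open sets.

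We need two results of Cass and Xu \cite{CX}. If $m$ is the convolution map from a twisted product of Schubert varieties onto its image, then
\begin{equation}\label{acyc}
Rm_*\Fp=\Fp .
\end{equation}
Also
\begin{equation}\label{mv}
R\Gamma_c(\Gr_{\le\mu}\cap S_\nu^-)=0\qquad(\nu\ne\mu).
\end{equation}
Both follow from the Demazure resolution, because $R\Gamma(\mathbb P^1)=\Fp$ and $R\Gamma_c(\mathbb A^1)=0$ in characteristic $p$.

For perverse $\Fp$-sheaves we refer to \cite{Ca,CL}. Let $Y$ be an irreducible variety of dimension $n$. The complex $\Fp[n]$ lies in ${}^pD^{\le0}$, and its zeroth perverse cohomology maps onto $\IC_Y$. Define a constructible complex $K_Y$ by the triangle
\[
K_Y\longrightarrow\Fp\longrightarrow\IC_Y[-n].
\]
Then $K_Y[n]\in{}^pD^{\le0}$. We call the closure of the support of $K_Y$ the \emph{defect locus} of $Y$. By \cite[Theorem 1.1]{CL}, $Y$ is Cohen--Macaulay exactly when $\Fp[n]$ is perverse, and $\varphi$-rational exactly when its defect locus is empty.

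The formation of $K_Y$ commutes with smooth pullback \cite[\S2]{Ca}. Hence it is enough to treat the varieties $X_u$, and the defect locus of $X_u$ is a union of Schubert varieties. Stabilizers in $I$ are connected, so the cohomology sheaves of $K_{X_u}$ are constant on each cell. Finally, the costalk condition on $\IC_Y$ gives
\begin{equation}\label{costalk}
H^i_Z(Y)=H^i_Z(Y,K_Y)\qquad(i\le\operatorname{codim}Z)
\end{equation}
for every nowhere dense locally closed $Z\subset Y$.

\section{Defects of Least Codimension}\label{S:least}

Suppose throughout this section that some $X_u$ has a nonempty defect locus. Let $c\ge1$ be the least codimension of such a locus, over all $u$. Call a pair $(v,u)$ \emph{critical} if $\ell(u)-\ell(v)=c$ and $X_v$ lies in the defect locus of $X_u$. Then $X_v^\circ$ is open in that locus. By \eqref{costalk}, $H^i_{X^\circ_v}(X_u)=H^i(X_v^\circ,K_{X_u})$ for $i\le c$. The cohomology sheaves of $K_{X_u}$ on $X_v^\circ$ lie in degrees at most $c$.

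Let $s$ be a simple reflection. If $us<u$, then $X_u$ is a $\mathbb P^1$-bundle in the direction of $s$, and its defect locus is a union of fibres. By the minimality of $c$, therefore,
\begin{equation}\label{desc}
(v,u)\text{ critical and }us<u\quad\text{imply}\quad vs<v.
\end{equation}

Now let $v<u$ satisfy $\ell(u)-\ell(v)=c$, $v<vs$ and $u<us$. Put $Y=X_u\tw X_s$, with projection $\pr:Y\to X_u$ and convolution $m:Y\to X_{us}$. The inverse image $m^{-1}(X^\circ_{vs})$ is the union of a closed part $\Sigma=X_v^\circ\tw X^\circ_s$ and a part $\Sigma'$ lying over the cell $X^\circ_{vs}$ of $X_u$. If $\Sigma'$ is not empty then $vs<u$, and $\Sigma'$ has codimension $c-1\ge1$. It then misses the defect locus of $Y$, so $H^i_{\Sigma'}(Y)=0$ for $i\le c-1$. Using \eqref{acyc}, we find that
\begin{equation}\label{step}
H^i_\Sigma(Y)\longrightarrow H^i_{X^\circ_{vs}}(X_{us})
\end{equation}
is bijective for $i<c$ and injective for $i=c$.

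\begin{lemma}\label{cm}
If $(v,u)$ is critical, then $K_{X_u}$ is concentrated in degree $c$ on $X_v^\circ$.
\end{lemma}
\begin{proof}
Use induction on $\ell(u)$. Choose $s$ with $us<u$. Then $vs<v$ by \eqref{desc}. Apply \eqref{step} to the pair $(vs,us)$. For $i<c$ its source vanishes, by induction if that pair is critical and by \eqref{costalk} if it is not. So $H^i(X_v^\circ,K_{X_u})=0$ for $i<c$. The cohomology sheaves are constant, and the lemma follows.
\end{proof}

Thus $E(v,u)=H^c_{X_v^\circ}(X_u)$ is the stalk of a nonzero constant sheaf. It is the lowest nonzero group and $I$ is connected, so it is also the corresponding group for the stack $I\backslash LG/I$. Inversion on $LG$ then interchanges left and right in all our statements.

\begin{lemma}\label{up}
Let $(v,u)$ be critical and $v<vs$. Then $u<us$, the pair $(vs,us)$ is critical, and there is an injection $\Theta:E(v,u)\to E(vs,us)$ characterized by $m^*\Theta\eta=\pr^*\eta$. The same holds for multiplication on the left.
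\end{lemma}
\begin{proof}
The first claim is \eqref{desc}. Since $\pr$ is smooth, $\pr^*$ identifies $E(v,u)$ with $H^c_\Sigma(Y)$. Now apply \eqref{step}.
\end{proof}

For dominant $\lambda<\mu$ let $\cH$ be the quotient by $L^+G$ of the union of the $\Gr_\nu$ with $\lambda\le\nu\le\mu$. Let $\cH_\lambda\subset\cH$ be its closed stratum. Let $\kappa$ be a positive multiple of $2\rho^\vee$, and put
\[
\lambda'=\lambda+2\kappa,\qquad\mu'=\mu+2\kappa,\qquad X=\bigcup_{\lambda'\le\nu\le\mu'}\Gr_\nu .
\]
Let $\widetilde X$ be the variety of triples $(y_2,y_1,y)$ with $y\in X$, such that the pairs $(e,y_2)$, $(y_2,y_1)$, $(y_1,y)$ have relative positions at most $\kappa$, $\mu$, $\kappa$. Let $m:\widetilde X\to X$ record $y$.

The position of $(y_2,y_1)$ is at least $\lambda$, and it can equal $\lambda$ only over $\Gr_{\lambda'}$. So it defines a map $\pr:\widetilde X\to\cH$. By \eqref{acyc}, each $\eta\in H^c_{\cH_\lambda}(\cH)$ determines a class $\eta'\in H^c_{\Gr_{\lambda'}}(X)$ with $m^*\eta'=\pr^*\eta$.

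\begin{proposition}\label{sph}
There are dominant $\lambda<\mu$ with $\langle2\rho,\mu-\lambda\rangle=c$, and a class $\eta\in H^c_{\cH_\lambda}(\cH)$, with the following property. For every $\kappa$, the variety $X$ is Cohen--Macaulay and $\eta'$ is nonzero at the generic point of $\Gr_{\lambda'}$.
\end{proposition}
\begin{proof}
For any $v$ there is a $b$ with $\ell(vbw_0)=\ell(v)+\ell(b)+\ell(w_0)$. To see this, choose a point of the coroot lattice very deep in the Weyl chamber that contains the alcove $v$. Let $vb$ be the alcove at that point which is nearest to the base alcove. It is minimal in its coset under the finite Weyl group, and every wall separating the base alcove from $v$ also separates it from $vb$.

Start with any critical pair. Apply Lemma~\ref{up} along a reduced word for $bw_0$, and then do the same on the left. Both members of the resulting pair are maximal in their double cosets under the finite Weyl group. So the pair is $(t_\lambda w_0,t_\mu w_0)$ with $\lambda<\mu$ dominant, where $t_\nu$ denotes translation by $\nu$. Since $X_{t_\mu w_0}\to\Gr_{\le\mu}$ is smooth, we have $E(t_\lambda w_0,t_\mu w_0)=H^c_{\cH_\lambda}(\cH)$. Let $\eta$ be any nonzero element.

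Lengths add in the product $t_\kappa\cdot t_\lambda w_0\cdot t_{w_0\kappa}=t_{\lambda'}w_0$. Applying Lemma~\ref{up} along reduced words for the outer factors gives a nonzero class $\eta''\in E(t_{\lambda'}w_0,t_{\mu'}w_0)$. Consider the twisted product of $X_{t_\mu w_0}$ with the Demazure varieties of these two words, restricted over $X$. It maps to $\widetilde X$ compatibly with $m$ and $\pr$. On it, $\eta'$ and $\eta''$ both pull back to $\pr^*\eta$. By \eqref{acyc}, $\eta''$ is the pullback of $\eta'$, so $\eta'\ne0$. Lemma~\ref{cm} shows that $\eta'$ is a section of a constant sheaf and that $\Fp[\dim X]$ is perverse.
\end{proof}

\section{Spaces with Moving Poles}\label{S:zas}

This section and the next prepare for Section~\ref{S:main}. Let $C$ be the completed algebraic closure of $k((\varpi))$. Our spaces are now diamonds over $C$, with the conventions of the appendix. Put
\[
D=\operatorname{Spd}\cO_{\bF}\times_k\operatorname{Spa}C,\qquad\Div^n=D^n/\mathfrak S_n .
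\]
One should think of $D$ as an open disc with coordinate $\pi$. Its point $o$, where $\pi=0$, has characteristic $p$. All its other points have characteristic zero.

A point of $\Div^n$ with values in $(R,R^+)$ is a divisor \cite[\S VI.1]{FS}. Locally it has an equation in $W(R^+)$ that is \emph{primitive of degree $n$}: the first $n$ coefficients are topologically nilpotent and the next is a unit. Conversely, every such element defines a point of $\Div^n$. Indeed, over an algebraically closed field it is a unit times a product of factors $\pi-[a]$ \cite[\S2.4]{FF}, and the space of factorizations is quasicompact over the base, hence a $v$-cover.

Given finitely many divisors, let $Q$ be the product of their equations with $\pi$. Let $\BB^+$ be the $Q$-adic completion of $W(R^+)[1/[\varpi]]$, and let $\BB=\BB^+[1/Q]$. The bounded parts of the Grassmannian $G(\BB)/G(\BB^+)$ are proper over the space of divisors \cite[\S VI.2]{FS}. A geometric fibre of the Grassmannian is a product over the zeros of $Q$, and the factor at $o$ is $\Gr$.

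Let $B'=TU'$ be a Borel subgroup. A geometric point of the Grassmannian lies in $U'(\BB)te$ for an element $t\in T(\BB)$ that is unique up to $T(\BB^+)$. The divisor of $t$, which has coefficients in $X_*(T)$, is the \emph{$B'$-position} of the point. Its degree is semicontinuous. On the locally closed subspaces where the degree is constant, the decomposition exists locally in families \cite[Proposition VI.3.1]{FS}.

For $\theta=\sum m_i\alpha_i^\vee$ with $m_i\ge0$, let $\Div^\theta=\prod\Div^{m_i}$. We write its points as $\Delta=\sum\Delta_i\alpha_i^\vee$.

\begin{definition}
The \emph{zastava space} $Z^\theta$ consists of the pairs $(\Delta,x)$ in which $\Delta\in\Div^\theta$ and $x$ has $B$-position $0$ and $B^-$-position $-\Delta$.

Let $\lambda<\mu$ be dominant and $\theta=\mu-\lambda$. The \emph{slice} $\cW$ consists of the triples $(\Delta,x_2,x_1)$, with $\Delta\in\Div^\theta$, that satisfy three conditions. The point $x_2$ has $B$-position $0$. The point $x_1$ has $B^-$-position $\mu\cdot o-\Delta$. The two points agree away from $o$, and $(x_2,x_1)$ has relative position at most $\mu$ at $o$.
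\end{definition}

Both spaces are locally closed in bounded parts of Grassmannians.

\begin{lemma}\label{slice}
Relative position at $o$ maps $\cW$ to $\cH$, and the inverse image of $\cH_\lambda$ is a single point. Moreover $R\Gamma_c(\cW)\cong R\Gamma_c(Z^\theta)$.
\end{lemma}
\begin{proof}
At a geometric point, let $\gamma\le\theta$ be the multiplicity of $\Delta$ at $o$. Let $-\nu\le0$ be the multiplicity at $o$ of the $B^-$-position of $x_2$. The relative position is then at least $\mu-\gamma+\nu$, which is at least $\lambda$. If it equals $\lambda$, then $\gamma=\theta$ and $\nu=0$. Hence $\Delta=\theta\cdot o$, $x_2=e$ and $x_1=\pi^\lambda e$.

The fibre of the map $(\Delta,x_2,x_1)\mapsto(\Delta,x_2)$ through this geometric point is $\Gr_{\le\mu}\cap S^-_{\mu-\gamma+\nu}$. The equality $\nu=\gamma$ holds exactly over $Z^\theta$, and there the fibre is one point. All other fibres have $R\Gamma_c=0$ by \eqref{mv}.
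\end{proof}

We now divide $Z^\theta$ into strata. Choose a minimal chain of adjacent Borel subgroups $B^-=B_0,B_1,\dots,B_l=B$ containing $T$, by the following induction. Take a maximal standard parabolic $MN$. Pass in $r$ steps from $B^-$ to $B_r=B_M^-N$, and then follow the chain chosen for $M$. Let $\beta_k$ be the root of $B_k$ that is not a root of $B_{k-1}$, and let $x_k(\cdot)$ parametrize its root subgroup. Put
\[
r_k=\hgt(\beta_k^\vee)-1 .
\]
The half sum of the roots of $B_{j-1}$ is $-\rho+\sum_{k<j}\beta_k$, and $-\beta_j$ is simple for $B_{j-1}$. Therefore
\begin{equation}\label{height}
\sum_{k<j}\langle\beta_k,\beta_j^\vee\rangle=r_j .
\end{equation}

For a point $x$ of $Z^\theta$, the $B_{k-1}$-position is the $B_k$-position minus $\Gamma_k\beta_k^\vee$, for an effective divisor $\Gamma_k$. Fixing the degrees $n_k$ of the $\Gamma_k$ defines a finite stratification of $Z^\theta$ by locally closed subspaces $Y_\bn$, indexed by the solutions of $\sum n_k\beta_k^\vee=\theta$. The stratum $Y_\bn$ maps to $\Div^\bn=\prod\Div^{n_k}$.

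Let $\xi_k$ be a local equation for $\Gamma_k$, and put $t_k=\prod_{j>k}\beta_j^\vee(\xi_j)^{-1}$. The groups $B_{k-1}$ and $B_k$ generate a parabolic. Project $x$ to the Grassmannian of its Levi factor. The image has the form $x_k(y_k)t_ke$, with $y_k\in\BB/\beta_k(t_k)\BB^+$. A computation in $\mathrm{SL}_2$ shows that the condition on the $B_{k-1}$-position says exactly that $y_k$ generates
\[
\mathcal L_k=\xi_k^{-1}\beta_k(t_k)\BB^+/\beta_k(t_k)\BB^+ .
\]
Let $P_\bn\to\Div^\bn$ be the space of tuples of generators of the $\mathcal L_k$. We have defined a map
\[
f:Y_\bn\longrightarrow P_\bn .
\]

\begin{definition}
A map of spaces over $\Div^\bn$ is an \emph{affine tower of type $(a_k)$} if it is a composite of torsors under groups $\mathfrak a/\mathfrak a\prod_k\xi_k^{b_k}$. Here each $\mathfrak a$ is an invertible $\BB^+$-module, and for each $k$ the exponents $b_k\ge0$ of the various steps add up to $a_k$.
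\end{definition}

\begin{proposition}\label{tower}
There is an affine tower $g:\widetilde Y\to Y_\bn$ of some type $(a_k)$ such that $fg$ is an affine tower of type $(a_k+r_k)$. It can be chosen so that $a_k=0$ whenever $\beta_k$ is simple.
\end{proposition}
\begin{proof}
We prove this for split reductive groups by induction on the semisimple rank. Projection to the Grassmannian of $M$ maps $Y_\bn$ to the analogous stratum $Y^M$, and it preserves $y_k$ for $k>r$. So it suffices to prove the assertion for the map from $Y_\bn$ to the space of data $(x_M;y_1,\dots,y_r)$, with $x_M\in Y^M$ and with only the indices $k\le r$ contributing. The resulting tower can then be combined with the one for $Y^M$ by a fibre product.

The roots $\beta_1,\dots,\beta_r$ are those of $N$, and only $\beta_1$ among them is simple. For $i<j\le r$, a commutator of the root groups of $\beta_i$ and $\beta_j$ involves only the $\beta_k$ with $i<k<j$. A commutator of $U_M^-$ with the root group of $\beta_j$ involves only the $\beta_k$ with $k<j$. In particular $U_M^-$ commutes with the root group of $\beta_1$.

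Put $t=t_r$ and $\xi=\xi_2\cdots\xi_r$. Changing the local equations only rescales the coordinates below by units. Locally a point of $Y_\bn$ has the form
\[
x=t\,v\,x_1(z_1)\cdots x_r(z_r)\,e,\qquad v\in U_M^-(\BB),\quad x_M=tve .
\]
The factors to the left of $x_k(z_k)$, apart from $t$, lie in the unipotent radical of the parabolic used to define $y_k$. Hence
\[
y_k=\beta_k(t)(z_k+c_k),
\]
where $c_k$ depends only on the point $x_{k+1}(z_{k+1})\cdots x_r(z_r)e$. So, given the later coordinates, prescribing $y_k$ confines $z_k$ to a coset of
\[
\mathfrak a_k=\prod_{k<j\le r}\xi_j^{-\langle\beta_k,\beta_j^\vee\rangle}\BB^+ .
\]
By descending induction, $z_2,\dots,z_r$ have poles only along $\xi$, of order bounded in terms of $\bn$.

Choose integers $b_0\gg b_1\gg\dots\gg b_r\gg0$. For $0\le k\le r$ put
\[
H_k=U_M^-(\xi^{b_0}\BB^+)\prod_{j\le k}x_j(\xi^{b_j}\BB^+)\prod_{k<j\le r}x_j(\BB^+),
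\]
and put $H_{-1}=(U_M^-N)(\BB^+)$. By the commutator relations, each $H_k$ is a normal subgroup of $H_{k-1}$. The quotient is $U_M^-(\BB^+/\xi^{b_0})$ for $k=0$, and $\BB^+/\xi^{b_k}$ for $k\ge1$. Let $\widetilde Y$ be the inverse image of $Y_\bn$ in $t\,(U_M^-N)(\BB)/H_r$. Then $\widetilde Y\to Y_\bn$ is an affine tower involving only $\xi_2,\dots,\xi_r$.

Right multiplication by $x_j(\delta)$, with $\delta\in\xi^{b_j}\BB^+$, adds $\delta$ to $z_j$ and conjugates the later factors. Their poles are bounded, so each later $z_k$ changes by an element of $\xi^{b_k}\BB^+$. Right multiplication by $U_M^-(\xi^{b_0}\BB^+)$ moves $v$ in its coset and changes every $z_k$ by an element of $\xi^{b_k}\BB^+$. Here the poles of $z_1$ do no harm, because $U_M^-$ commutes with $x_1(z_1)$. These changes are triangular. So a point of $\widetilde Y$ is the same thing as a class of $v$ modulo $U_M^-(\xi^{b_0}\BB^+)$ together with classes of the $z_k$ modulo $\xi^{b_k}$.

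Given $(x_M;y_1,\dots,y_r)$, the class of $v$ ranges over a torsor under $U_M^-(\BB^+/\xi^{b_0})$. The classes of $z_r,\dots,z_1$ then range in turn over torsors under $\mathfrak a_k/\xi^{b_k}\BB^+$. This is an affine tower. By \eqref{height}, its total exponent of $\xi_j$ exceeds that of the first tower by $r_j$.
\end{proof}

\section{A Vanishing Theorem}\label{S:van}

Let $\chi$ be the sheaf on $D$ that equals $\Fp(-1)$ away from $o$ and has stalk zero at $o$. Write $\chi^r$ for its tensor powers, with the convention that $\chi^0$ is the constant sheaf on all of $D$. The sheaf $(\chi^r)^{\boxtimes n}$ descends to a sheaf $\chi^r_n$ on $\Div^n$. Under the addition map $\add$ of divisors, $\chi^r_{m+n}$ pulls back to $\chi^r_m\boxtimes\chi^r_n$.

Call an integer $r\ge0$ \emph{resonant} if it is a positive multiple of $d$. Call a positive coroot resonant if its height minus one is resonant.

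\begin{lemma}\label{thom}
If $g$ is an affine tower of type $(a_k)$, then $Rg_!\Fp$ is the pullback of $\boxtimes_k\chi^{a_k}_{n_k}\,[-2\sum a_kn_k]$.
\end{lemma}
\begin{proof}
Pull back along $\prod D^{n_k}\to\Div^\bn$, which has finite fibres. The tower then refines to a tower of torsors under line bundles, each on the untilt given by one coordinate in $D$. The affine line has $R\Gamma_c=\Fp(-1)[-2]$ in characteristic zero and $R\Gamma_c=0$ in characteristic $p$. So the first Chern class of the projective completion identifies the direct image at each step with $\chi[-2]$. On each stalk the resulting isomorphism is a product of trace maps of affine lines. It does not depend on the ordering of the points, and so it descends.
\end{proof}

\begin{proposition}\label{push}
The complex $Rf_!\Fp$ on $P_\bn$ is the pullback of $\boxtimes_k\chi^{r_k}_{n_k}\,[-2\sum r_kn_k]$.
\end{proposition}
\begin{proof}
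Consider the open set where $\Gamma_k$ avoids $o$ for every nonsimple $\beta_k$. There the sheaf $\boxtimes\chi^{a_k}_{n_k}$ is invertible, for the tower $g$ of Proposition~\ref{tower}. The formula follows on this set from Lemma~\ref{thom}, applied to $g$ and $fg$, and from the projection formula. It remains to show that the stalks of $Rf_!\Fp$ vanish elsewhere.

A geometric fibre of $f$ is a product over the points of the divisors. It suffices to show that $R\Gamma_c(\Phi)=0$, where $\Phi$ is the factor at $o$. Let $n_k'$ be the multiplicity of $\Gamma_k$ at $o$. Then $\delta=\sum r_kn_k'$ is positive. The variety $\Phi\subset\Gr$ is a fibre of a morphism of varieties defined over a finite field. By constructibility we may assume that $\Phi$ itself is defined over a finite field $\mathbb F_q$.

Fixing $y_l,y_{l-1},\dots,y_1$ in turn imposes a closed condition at each stage. So $\Phi$ is closed in $S_0$, and it is affine. By Proposition~\ref{tower}, there is an iterated $\mathbb G_a$-torsor over $\Phi$ whose total space is an affine space, of dimension $\delta$ more than the dimension of the fibres. It follows that $\Fp[\delta]$ is perverse on $\Phi$, and that $\Phi$ has $q^{\delta m}$ points over $\mathbb F_{q^m}$.

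By Artin vanishing \cite[Corollary 5.4]{BBLSZ}, only $H^\delta_c(\Phi)$ can be nonzero. The zeta function of $\Phi$ is $(1-q^\delta T)^{-1}$, which is $1$ modulo $p$. By the congruence formula \cite{De}, $\det(1-T\,\mathrm{Frob}\mid H_c^\delta(\Phi))=1$. Frobenius is invertible, so $H^\delta_c(\Phi)=0$.
\end{proof}

Let $\sigma:D^n\to\Div^n$ be the quotient map, and put
\[
\Lambda^n=\sigma_*\Fp\Big/\sum_\tau(\sigma_*\Fp)^\tau ,
\]
where $\tau$ runs over the transpositions. Looking at stalks, one sees that $\Lambda^n$ is the sign local system on the reduced divisors, extended by zero. For a composition $n=\sum n_s$, the sheaf $\add_*(\boxtimes\Lambda^{n_s})$ is the quotient of $\sigma_*\Fp$ obtained by using only the transpositions in $\prod\mathfrak S_{n_s}$. So there is a \emph{product map} $\add_*(\boxtimes\Lambda^{n_s})\to\Lambda^n$.

\begin{lemma}\label{summand}
Write $n=\sum_s p^{e_s}$, using each power of $p$ at most $p-1$ times. Then $\Lambda^n$ is a direct summand of $\add_*(\boxtimes_s\Lambda^{p^{e_s}})$.
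\end{lemma}
\begin{proof}
Over the reduced divisors, $\add$ is finite \'etale and the product map is its trace. Adjunction gives a map in the other direction there. This map extends to $\Div^n$ because $\Lambda^n$ is an extension by zero. The composite is multiplication by $n!/\prod(p^{e_s})!$, which is prime to $p$.
\end{proof}

\begin{lemma}\label{gens}
Let $Y$ be a space over $\Div^n$, and let $\mathcal L$ be a line bundle on the tautological divisor $\Gamma$ over $Y$. Let $q:P\to Y$ be the space of generators of $\mathcal L$. Then $Rq_!\Fp$ is a successive extension of the pullbacks of
\[
\add_*\bigl(\Lambda^j\boxtimes\chi^1_{n-j}\bigr)[j-2n],\qquad0\le j\le n .
\]
\end{lemma}
\begin{proof}
Let $A_j$ be the space of triples $(\Gamma',\Gamma'',y)$ over $Y$ in which $\Gamma=\Gamma'+\Gamma''$, the degree of $\Gamma'$ is $j$, and $y$ is a section of $\mathcal L$ vanishing on $\Gamma'$. Then $P$ is open in $A_0$, and $A_j\to A_0$ is proper with finite fibres. Let $\mathcal K^j$ be the direct image on $A_0$ of the sheaf $\Lambda^j$ in the variable $\Gamma'$. Its stalk at $y$ is $\bigwedge^j\Fp^S$, where $S$ is the set of points of $\Gamma$ at which $y$ vanishes.

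Restrict to the space on which one more zero of $y$ is marked, and apply the product map. This defines $\mathcal K^j\to\mathcal K^{j+1}$. On stalks it is exterior multiplication by $\sum_{s\in S}s$. So $\mathcal K^\bullet$ is exact where $S$ is nonempty, and it resolves the extension by zero of $\Fp$ from $P$. Finally, $A_j$ is an affine tower over the space of pairs $(\Gamma',\Gamma'')$, with group $\mathcal L(-\Gamma')|_{\Gamma''}$. Apply Lemma~\ref{thom}.
\end{proof}

\begin{lemma}\label{conf}
Given a graph on $\{1,\dots,m\}$, let $\Omega\subset D^m$ be the complement of the diagonals corresponding to its edges. Let $s_1,\dots,s_m\ge0$ be integers. Then
\[
H^i_c(\Omega,\boxtimes_j\chi^{s_j})=0\qquad(i<m).
\]
This also holds for $i=m$, provided that there is a nonempty union $J$ of components of the graph for which $\sum_{j\in J}s_j$ is not resonant.
\end{lemma}
\begin{proof}
Let $\Omega'$ be obtained by deleting one edge from the graph. Its closed subset $\Omega''=\Omega'\setminus\Omega$ is the space attached to the graph with that edge contracted. The exponent at the new vertex is the sum of the two old exponents. By the exact sequence
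\[
H^{i-1}_c(\Omega'')\to H^i_c(\Omega)\to H^i_c(\Omega')
\]
and induction, we may assume that $\Omega=D^m$. The extra hypothesis then implies that some $s_j$ is not resonant.

Let $F_\infty$ be the completion of $\bF(\mu_{p^\infty})$, and let $\mathfrak G$ be its Galois group over $\bF$. The tilt of $\cO_{F_\infty}$ is $k[[t^{1/p^\infty}]]$. So $\widetilde D=\operatorname{Spd}\cO_{F_\infty}\times_k\operatorname{Spa}C$ is the perfected open unit disc over $C$. The map $q:\widetilde D\to D$ is a $\mathfrak G$-torsor away from $o$, and it has one point over $o$. Put
\[
\mathcal R^s=R\Gamma\bigl(\mathfrak G,\,q_*\Fp\otimes\Fp(-s)\bigr).
\]
For $a\ge1$, the compactly supported cohomology of an exterior product of $a$ such complexes is the $\mathfrak G^a$-cohomology of a twist of $R\Gamma_c(\widetilde D^a)$. By Lemma~\ref{disc} it lies in degrees at least $a+1$.

The complex $\mathcal R^s$ agrees with $\chi^s$ away from $o$. Its stalk at $o$ is $R\Gamma(\mathfrak G,\Fp(-s))$, which is zero unless $d$ divides $s$. So $\chi^s$ is an extension of $\mathcal R^s$ by a complex supported at $o$. That complex lies in degrees at least $1$ in all cases, and in degrees at least $2$ if $s$ is not resonant.

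Substitute this in each of the $m$ factors. A term containing at least one factor $\mathcal R^{s_j}$ has its cohomology in degrees at least $m+1$. The one remaining term is supported at $(o,\dots,o)$. It lies in degrees at least $m$, and in degrees at least $m+1$ if some $s_j$ is not resonant.
\end{proof}

\begin{theorem}\label{van}
Suppose that $\theta\ne0$ is not a sum of resonant coroots. Then $H^i_c(Z^\theta)=0$ for $i\le\langle2\rho,\theta\rangle$.
\end{theorem}
\begin{proof}
It is enough to treat each $Y_\bn$. Put $c=\langle2\rho,\theta\rangle=2\sum n_k(r_k+1)$. Apply Proposition~\ref{push}, and then apply Lemma~\ref{gens} to each of the generators $y_k$. This exhibits $R\Gamma_c(Y_\bn)$ as a successive extension of the complexes
\[
R\Gamma_c\Bigl(\prod_k\Div^{j_k}\times\Div^{n_k-j_k},\ \boxtimes_k\bigl((\Lambda^{j_k}\otimes\chi^{r_k}_{j_k})\boxtimes\chi^{r_k+1}_{n_k-j_k}\bigr)\Bigr)[m-c],
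\]
where $0\le j_k\le n_k$ and $m=\sum j_k$. We must show that, before the shift, this cohomology vanishes in degrees at most $m$.

Suppose first that $j_k<n_k$ for some $k$. The sheaf $\Lambda^{j_k}$ is supported on reduced divisors. Stratify the other factors by multiplicities. Each resulting stratum has a finite \'etale Galois cover of the kind considered in Lemma~\ref{conf}, with at least $m+1$ coordinates, on which the sheaf is an exterior product of powers of $\chi$. That lemma and the Hochschild--Serre spectral sequence give the vanishing.

Now suppose that $j_k=n_k$ for all $k$. By hypothesis there is a $k$ with $n_k>0$ and $r_k$ not resonant. By Lemma~\ref{summand} we may replace the factor $\Div^{n_k}$ by a product of factors $\Div^{p^e}$, each carrying $\Lambda^{p^e}\otimes\chi^{r_k}_{p^e}$. Pass again to the Galois cover that orders the points within each factor. It has $m$ coordinates. Let $J$ be the set of coordinates of one factor $\Div^{p^e}$. The sum of the exponents over $J$ is $p^er_k$, which is not resonant because $d$ is prime to $p$. The second part of Lemma~\ref{conf} finishes the proof.
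\end{proof}

\section{The Main Theorem}\label{S:main}

What remains is to connect the algebraic class of Section~\ref{S:least} with the slice. The vanishing theorem makes the class trivial outside a compact subset of $\cW$. Convolution shrinks that subset until it can be seen in an ordinary analytic neighbourhood of a point of a Schubert variety.

\begin{proposition}\label{kill}
For $\lambda$, $\mu$ and $c$ as in Proposition~\ref{sph}, we have $H^c_c(Z^{\mu-\lambda})\ne0$.
\end{proposition}
\begin{proof}
Suppose that this group is zero, and write $\theta=\mu-\lambda=\sum m_i\alpha_i^\vee$. By Lemma~\ref{slice}, the class $\eta$ pulls back to a class on $\cW$ supported at one point, and $H^c_c(\cW)=0$. Hence there is a compact set $K\subset\cW$ containing that point such that $\eta$ becomes zero in $H^c_K(\cW)$. We take $\kappa=2j\rho^\vee$, where $j$ is large in terms of $K$, and use the notation of Proposition~\ref{sph}.

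\emph{A transversal at $\lambda'$.} Near the generic point of $\Gr_{\lambda'}$, choose a map from $X$ to an affine space of dimension $\dim\Gr_{\lambda'}$ that is generically finite on $\Gr_{\lambda'}$. Take its geometric generic fibre, which is a variety over an algebraically closed field $k'$. Let $V=\operatorname{Spec}A$ be an \'etale neighbourhood in this fibre of a point $x_0$ lying over $\Gr_{\lambda'}$. Then $V$ is Cohen--Macaulay of dimension $c$, and $\eta'$ is nonzero in $H^c_{x_0}(V)$.

After shrinking $V$, we may assume that $x_0$ is its only point over $\Gr_{\lambda'}$, and that $V\to X$ lifts to an element $g\in G(W(A)[1/\pi])$. Multiplying on both sides by elements of $G(W(k'))$, we arrange that $g(x_0)=\pi^{\lambda'}$.

Let $E_i$ be an integral representation of $G$ with lowest weight $-\omega_i$. The matrix of $\pi^{\langle\omega_i,\mu'\rangle}g$ on $E_i$ has entries in $W(A)$. Let $\mathcal F\subset A$ consist of the first $m_i$ coefficients of all these entries, for all $i$. The elements of $\mathcal F$ vanish simultaneously exactly where $g$ has type at most $\lambda'$, that is, at $x_0$.

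Let $Q_i$ be the diagonal entry belonging to the lowest weight vector of $E_i$. Its value at $x_0$ is $\pi^{m_i}$. Put $Q=\pi\prod Q_i$. Over $W(A)[1/Q]$ we have the Gauss decomposition
\[
g=u\,t\,v,\qquad u\in U,\quad v\in U^-,\quad t=\pi^{2\kappa}t_0,\quad t_0=\pi^\mu\prod_i\alpha_i^\vee(Q_i)^{-1}.
\]

\emph{The map to the slice.} Choose a complete algebraically closed extension $C'$ of $C$ whose ring of integers contains $k'$. Let $\cV$ be the tube of $x_0$ over $C'$, as defined before Lemma~\ref{tube}. Let $\widetilde\cV\to\cV$ be the pullback of $m:\widetilde X\to X$. On $\cV$ each $Q_i$ is primitive of degree $m_i$, so the $Q_i$ define a map $\Delta:\cV\to\Div^\theta$. On $\widetilde\cV$ put
\[
\psi(y_2,y_1,ge)=(\Delta,x_2,x_1),\qquad x_2=\pi^{-\kappa}u^{-1}y_2,\quad x_1=\pi^{-\kappa}u^{-1}y_1 .
\]
This is a map to a product of two Grassmannians over $\Div^\theta$, and it preserves the relative position at $o$.

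The point $x_2$ has $B$-position $0$ exactly when $y_2\in S_\kappa$. Since $x_1=t_0\pi^\kappa v\,g^{-1}y_1$, the point $x_1$ has $B^-$-position $\mu\cdot o-\Delta$ exactly when $g^{-1}y_1\in S^-_{-\kappa}$. Both $y_2$ and $g^{-1}y_1$ lie in $\Gr_{\le\kappa}$, because $w_0\kappa=-\kappa$. So these conditions are open, and $\psi^{-1}(\cW)$ is open in $\widetilde\cV$.

The only point of $\widetilde\cV$ at which $(y_2,y_1)$ has position $\lambda$ is $(\pi^\kappa e,\pi^{\kappa+\lambda}e,\pi^{\lambda'}e)$, and it lies in $\psi^{-1}(K)$. The set $\psi^{-1}(K)$ is closed in $\widetilde\cV$ because $K$ is compact. By excision, $\pr^*\eta$ becomes zero in $H^c_{\psi^{-1}(K)}(\widetilde\cV)$.

\emph{The estimate.} We claim that, after replacing $\varpi$ by a root depending only on $K$, we have $|\phi|\le|\varpi|$ on $\psi^{-1}(K)$ for all $\phi\in\mathcal F$.

Take a point of $\psi^{-1}(K)$ with values in a complete algebraically closed field $C''$, and write $W=W(\cO_{C''})$. The image of $K$ in $\Div^\theta$ is compact. So we can choose the root of $\varpi$ in such a way that
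\begin{equation}\label{Qi}
Q_i\in\pi^{m_i}W^\times+[\varpi]W .
\end{equation}
Write $x_2=u_2e$ and $x_1=t_0v_1e$, with $u_2\in U(\BB)$ and $v_1\in U^-(\BB)$. We may choose $u_2$ and $v_1$ to have coordinates in $([\varpi]Q)^{-a}W$, where $a$ depends only on $K$. To see this, cover $K$ by finitely many affinoid perfectoid spaces on which $u_2$ and $v_1$ exist, and approximate their coordinates $Q$-adically by elements of $W(R^+)[1/[\varpi]Q]$.

The point $\pi^{-\kappa}u^{-1}e$ agrees with $x_2$ away from $o$. At $o$ it lies in $u_2(\Gr_{\le\kappa}\cap S_{-\kappa})$, which is the single point $u_2\pi^{-\kappa}e$. In the same way, the point $\pi^{-\kappa}u^{-1}ge=t_0\pi^\kappa ve$ must be $t_0v_1\pi^\kappa e$. Therefore
\[
u^{-1}\in\pi^\kappa u_2\pi^{-\kappa}\,U(\BB^+),\qquad v\in\pi^{-\kappa}v_1\pi^\kappa\,U^-(\BB^+).
\]
Both conjugations multiply every coordinate by a multiple of $\pi^{2j}$.

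Choose $b$ so large, in terms of $a$, that changing coordinates in $Q^{-a}\BB^+$ by elements of $Q^{b-a}\BB^+$ does not change the coset modulo $U(\BB^+)$ or $U^-(\BB^+)$. By \eqref{Qi}, for $j$ large in terms of $a$, $b$ and $\theta$, we have $\pi^{2j}\in Q^bW+[\varpi]^{a+1}W$. This fixes $j$. We obtain
\[
u^{-1}=u_0h_1,\qquad v=v_0h_2,
\]
where $u_0$ and $v_0$ have coordinates in $[\varpi]W[1/Q]$, while $h_1$ and $h_2$ have coordinates in $\BB^+$.

The coordinates of $h_1$ and $h_2$ also lie in $W[1/Q]$. Now $W[1/Q]\cap\BB^+=W$. Indeed, $Q$ is a unit times a product of elements $\zeta$ of degree one, and for each of them $W/\zeta$ is a valuation ring with fraction field $\BB^+/\zeta$. So $h_1,h_2\in G(W)$.

Reduce the equation $g=h_1^{-1}u_0^{-1}\,t\,v_0h_2$ modulo $[\varpi]$. By \eqref{Qi}, in $G((W/[\varpi])[1/\pi])$ we get
\[
g\in h_1^{-1}\,\pi^{\lambda'}\,T(W/[\varpi])\,h_2 .
\]
Since $\pi$ is not a zero divisor in $W/[\varpi]$, every entry of $\pi^{\langle\omega_i,\mu'\rangle}g$ on $E_i$ lies in $\pi^{m_i}W+[\varpi]W$. This proves the claim.

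\emph{The contradiction.} The inequalities $|\phi|\le|\varpi|$, for $\phi\in\mathcal F$, define a compact subset $K'$ of $\cV$. We have shown that $m^*\eta'=\pr^*\eta$ becomes zero in $H^c_{m^{-1}(K')}(\widetilde\cV)$. By \eqref{acyc} and property (iii) of the appendix, this group is $H^c_{K'}(\cV)$. So $\eta'$ becomes zero in $H^c_c(\cV)$. Lemma~\ref{tube} now gives $\eta'=0$ in $H^c_{x_0}(V)$, which is false.
\end{proof}

\begin{theorem}[\textbf{Main Theorem}]\label{main}
Let $G$ be a connected reductive group over $F$ that splits over $\bF$. Let $h$ be the largest Coxeter number of its simple factors, and let $d=[\bF(\mu_p):\bF]$. Let $X$ be a Schubert variety in a Witt vector affine flag variety of $G$, of any parahoric level.
\begin{enumerate}
\item If $d\ge h-1$, then $X$ is $\varphi$-rational. In particular this holds if $F$ is unramified over $\mathbb Q_p$ and $p\ge h$.
\item In all cases, $X$ is $\varphi$-rational outside a closed subset of codimension at least $2d+2$.
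\end{enumerate}
\end{theorem}
\begin{proof}
By Section~\ref{S:sch} we may assume that $G$ is split and simply connected and that $X=X_u$. Suppose that some defect locus is nonempty, and let $c$ be the least codimension of such a locus. By Propositions~\ref{sph} and~\ref{kill}, there is a $\theta\ne0$ with $\langle2\rho,\theta\rangle=c$ and $H^c_c(Z^\theta)\ne0$. By Theorem~\ref{van}, $\theta$ is a sum of resonant coroots.

A resonant coroot has height at least $d+1$. So $c\ge2d+2$, which proves (2). Heights are at most $h-1$, so $d\le h-2$, which proves (1).
\end{proof}

\section{Comparison with the Function Field Case}\label{S:comp}

In the two corollaries, $G$ is as in the Main Theorem and $d\ge h-1$. They give the Witt vector versions of results that Cass \cite{Ca} proved over $k((t))$.

\begin{corollary}
Every Schubert variety $X$ is Cohen--Macaulay as a perfect scheme, and $\IC_X=\Fp[\dim X]$. The local rings of every scheme of finite type with perfection $X$ are $F$-nilpotent.
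\end{corollary}
\begin{proof}
These follow from $\varphi$-rationality; see \cite[Theorem 1.1]{CL} and the discussion after it.
\end{proof}

For $F=\mathbb Q_p$ and $p\ge n$ this applies to the variety of lattices of determinant one in $p^{-r}W(k)^n$, for every $r$. This is the set of special lattices studied in \cite{HS}. We make no claim that any particular model of finite type is Cohen--Macaulay.

\begin{corollary}
Convolution preserves the category of $L^+G$-equivariant perverse $\Fp$-sheaves on $\Gr$, and $\IC_\lambda*\IC_\mu=\IC_{\lambda+\mu}$. Total cohomology is an exact and faithful functor on this category, and it takes each simple object to a line.
\end{corollary}
\begin{proof}
Stabilizers are connected, so the simple objects are the $\IC_\mu$. These are shifted constant sheaves. The formula for their convolution is therefore \eqref{acyc}. Every object has finite length, so every convolution is perverse.

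By the Demazure resolution, $R\Gamma(\IC_\mu)=\Fp[\langle2\rho,\mu\rangle]$. The parity of $\langle2\rho,\mu\rangle$ is constant on each component of $\Gr$. So all connecting maps in cohomology vanish, and the last assertion follows.
\end{proof}

\begin{remark}
Over $k((t))$ every point of the disc has characteristic $p$, and the sheaf $\chi$ is zero. For Witt vectors it is not, and the resonant strata do carry cohomology. For example, let $G=\mathrm{SL}_3$ and $\mu_p\subset\bF$, and let $\theta$ be the highest coroot. The stratum with a single pole of type $\theta$ has
\[
H^4_c(Y_\bn)=H^1_c(D\setminus\{o\},\Fp)\ne0 .
\]
To remove the hypothesis $d\ge h-1$ by this method, one would have to show that such classes do not extend to $Z^\theta$. We have not done this in general, and we have no example showing that the hypothesis is needed.
\end{remark}

\appendix
\section{Compact Supports on Diamonds}

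The diamonds in this paper are locally spatial and partially proper over the base field. The open and closed subsets that we use are inverse images of such subsets of the maximal Hausdorff quotient, and ``compact'' refers to that quotient. We have $R\Gamma_c(Y,-)=\varinjlim_KR\Gamma_K(Y,-)$, where $K$ runs over the compact subsets. The functor $Rf_!$ is the direct image with proper supports; see \cite[\S22]{Sch}, and \cite[\S4.1]{LNRZ} for $p$-torsion coefficients. General base change fails for $\Fp$-sheaves, and we never use it. We use only the following.
\begin{enumerate}
\item[(i)] The functors $Rf_!$ are compatible with composition and with filtered colimits, and there is an excision triangle for a closed subset and its complement.
\item[(ii)] The functor $Rf_!$ commutes with quasi-pro-\'etale base change. This follows from \cite[Corollary 16.10(ii)]{Sch}, which holds for all coefficients. It applies to geometric points, so the stalks of $Rf_!$ are the compactly supported cohomology of the fibres, and the projection formula follows. It also applies to the addition maps of divisors, which are proper with finite fibres.
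\item[(iii)] Direct image along a proper morphism of schemes commutes with analytification, for all torsion sheaves \cite[Theorem 3.7.2]{Hu}. In particular a variety and its analytification have the same $R\Gamma_c$.
\end{enumerate}
A class on the stack $\cH$ is pulled back to $\cW$ through the maps $\operatorname{Spa}(R,R^+)\to\operatorname{Spec}R$ and $v$-descent \cite[\S14]{Sch}. Perfection does not change \'etale sites, so the next two lemmas may be proved on models of finite type.

\begin{lemma}\label{disc}
Let $\mathbb D^m$, with $m\ge1$, be the open unit polydisc over a complete algebraically closed field of characteristic $p$. Then $H^i_c(\mathbb D^m,\Fp)=0$ for $i\le m$.
\end{lemma}
\begin{proof}
Cover the complement of a smaller closed polydisc by the $m$ sets on which one coordinate is large. The \v Cech complex shows that $H^i_c(\mathbb D^m,\cO)=0$ for $i<m$. It also shows that $H^m_c(\mathbb D^m,\cO)$ consists of the series $\sum a_\nu s^{-\nu}$, with all $\nu_j\ge1$, that converge when all $|s_j|$ are close to $1$. Frobenius multiplies the exponents by $p$, so it fixes no nonzero series. Apply the Artin--Schreier sequence.
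\end{proof}

Let $V=\operatorname{Spec}A$ be a variety over an algebraically closed field $k'$, and let $x_0$ be a closed point. Let $C'$ be a complete algebraically closed field with $k'\subset\cO_{C'}$. The \emph{tube} $\cV$ of $x_0$ is the open subspace of the analytification of $V_{C'}$ on which the functions vanishing at $x_0$ are topologically nilpotent.

\begin{lemma}\label{tube}
If $V$ is Cohen--Macaulay of dimension $c\ge1$, then $H^c_{x_0}(V)\to H^c_c(\cV)$ is injective.
\end{lemma}
\begin{proof}
Let $\eta\ne0$ lie in $H^c_{x_0}(V)$. Since $H^{c-1}_{x_0}(V,\cO)=0$, the Artin--Schreier sequence shows that $\eta$ is nonzero in $H^c_{x_0}(V,\cO)$. Let $\widehat A$ be the completed local ring at $x_0$ of a model of finite type. The image $\bar\eta$ of $\eta$ in $H^c_{x_0}(\widehat A)$ is then nonzero as well.

A system of parameters makes $\widehat A$ finite over $S=k'[[s_1,\dots,s_c]]$, and makes $\cV$ finite over $\mathbb D^c$. The direct image of $\cO_\cV$ is $\widehat A\otimes_S\cO_{\mathbb D^c}$. By local duality there is an $S$-linear map $\tau:\widehat A\to S$ with $\tau(\bar\eta)\ne0$ in the top local cohomology of $S$. That module consists of the finite sums $\sum a_\nu s^{-\nu}$, so it injects into $H^c_c(\mathbb D^c,\cO)$. Thus the composite
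\[
H^c_c(\cV)\longrightarrow H^c_c(\cV,\cO)\overset{\tau}{\longrightarrow}H^c_c(\mathbb D^c,\cO)
\]
does not kill the image of $\eta$.
\end{proof}

\begin{thebibliography}{BBLSZ}
\bibitem[AGLR]{AGLR} J. Ansch\"utz, I. Gleason, J. Louren\c co and T. Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.
\bibitem[BBLSZ]{BBLSZ} B. Bhatt, M. Blickle, G. Lyubeznik, A. Singh and W. Zhang, \emph{Applications of perverse sheaves in commutative algebra}, arXiv:2308.03155.
\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem[BFK]{BFK} A. Braverman, M. Finkelberg and D. Kazhdan, \emph{Affine Gindikin--Karpelevich formula via Uhlenbeck spaces}, in Contributions in Analytic and Algebraic Number Theory, Springer, 2012.
\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. 23 (2019).
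\bibitem[Ca]{Ca} R. Cass, \emph{Perverse $\mathbb F_p$-sheaves on the affine Grassmannian}, arXiv:1910.03377.
\bibitem[CL]{CL} R. Cass and J. Louren\c co, \emph{Mod $p$ sheaves on Witt flags}, arXiv:2503.01796.
\bibitem[CX]{CX} R. Cass and Y. Xu, \emph{Geometrization of the Satake transform for mod $p$ Hecke algebras}, arXiv:2211.16226.
\bibitem[De]{De} P. Deligne, \emph{Fonctions $L$ mod $\ell^n$ et modulo $p$}, in SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.
\bibitem[Fa]{Fa} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003).
\bibitem[FF]{FF} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[FM]{FM} M. Finkelberg and I. Mirkovi\'c, \emph{Semi-infinite flags I}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).
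\bibitem[Hab]{Hab} W. J. Haboush, \emph{Infinite dimensional algebraic geometry: algebraic structures on $p$-adic groups and their homogeneous spaces}, Tohoku Math. J. 57 (2005).
\bibitem[HS]{HS} W. J. Haboush and A. Sano, \emph{The normality of certain varieties of special lattices}, arXiv preprint, 2014.
\bibitem[Ham]{Ham} L. Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.
\bibitem[Hu]{Hu} R. Huber, \emph{\'Etale Cohomology of Rigid Analytic Varieties and Adic Spaces}, Vieweg, 1996.
\bibitem[Kam]{Kam} J. Kamnitzer, \emph{Mirkovi\'c--Vilonen cycles and polytopes}, Ann. of Math. 171 (2010).
\bibitem[Kr]{Kr} M. Kreidl, \emph{On $p$-adic lattices and Grassmannians}, Math. Z. 276 (2014).
\bibitem[LNRZ]{LNRZ} S. Li, W. Nizio\l, E. Reinecke and B. Zavyalov, \emph{Poincar\'e duality for pro-\'etale $\mathbf Q_p$-local systems}, arXiv:2609.12110.
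\bibitem[McN]{McN} P. McNamara, \emph{Metaplectic Whittaker functions and crystal bases}, Duke Math. J. 156 (2011).
\bibitem[Sch]{Sch} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[Zhu]{Zhu} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).
\end{thebibliography}
\end{document}
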